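\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\OO{{\mathcal O}}
\def\eps{\varepsilon}
\def\wh#1{\widehat{#1}}
\def\wt#1{\widetilde{#1}}
\def\ol#1{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}

\subjclass[2020]{14J45, 14L30, 14E18}

\begin{document}

\title[Smooth Fano varieties of given complexity]%
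{Birational boundedness of smooth Fano varieties with a torus action of given complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth Fano variety with a torus action of complexity~$c$, of any dimension and Picard number, has an extremal fixed point component in a bounded family depending only on~$c$. Thus these varieties are bounded up to equivariant birational equivalence and torus factors. The proof rests on a theorem about arbitrary smooth Fano varieties: an anticanonical $\QQ$-divisor that is log canonical near a subvariety of codimension~$d$ has log canonical threshold at least $1/(1+4^d d!)$, whatever the dimension.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with finiteness in the classification of smooth Fano varieties with a torus action. We work over an algebraically closed field $\KK$ of characteristic zero. The \emph{complexity} of an effective action of a torus $\TT$ on a variety~$X$ is $\dim(X)-\dim(\TT)$. In each fixed dimension, the smooth Fano varieties are bounded by the theorem of Koll\'ar, Miyaoka and Mori~\cite{KMM}. We ask what remains of this if one fixes only the complexity.

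The known classifications in arbitrary dimension concern small Picard numbers. For Picard number one and complexity one, Liendo and S\"u\ss~\cite{LiSu} find only two quadrics besides the projective spaces. In complexity~$c$, Ghirlanda and Hausen~\cite{GhHa} show that Picard number one forces $\dim(X)\le 2c+2$ unless $X$ is a projective space. For Picard number two, the toric case is due to Kleinschmidt~\cite{Kl}, complexity one to Fahrner, Hausen and Nicolussi~\cite{FHN}, and general arrangement varieties of complexity two are treated in~\cite{HHW}. Here the dimension is unbounded. Still, \cite[Cor.~1.3]{FHN} exhibits a finiteness property: the non-toric Fano varieties classified there all come from varieties of dimension at most seven by duplicating free weights.

We prove a finiteness statement valid for every complexity, dimension and Picard number. Call a connected component $F$ of the fixed point set $X^\TT$ \emph{extremal} if it is the source of some one-parameter subgroup $\lambda$ with $X^\lambda=X^\TT$, that is, if $\lim_{t\to0}\lambda(t)\cdot x\in F$ for general $x\in X$. Such an $F$ is smooth, and its dimension is at most the complexity.

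\begin{theorem}
\label{thm:main1}
For every $c\ge0$ there is a bounded family $\mathcal F_c$ of polarized smooth projective varieties with the following property. Every smooth Fano variety $X$ with a torus action of complexity $c$ has an extremal fixed point component $F$ such that $(F,-K_X|_F)$ belongs to $\mathcal F_c$.
\end{theorem}

For the trivial torus, this is the boundedness of smooth Fano varieties of dimension~$c$. In general, an extremal component determines the equivariant birational type, and we obtain the following.

\begin{corollary}
\label{cor:birat}
Fix $c\ge0$ and let $X$ run through the smooth Fano varieties of all dimensions with an action of a torus $\TT$ of complexity $c$.
\begin{enumerate}
\item
$X$ is equivariantly birational to $F\times\PP_{c-\dim(F)}\times\TT$ with $F$ from $\mathcal F_c$, where $\TT$ acts on the last factor. In particular, the quotients $X/\TT$ are birationally bounded and the varieties $X$ are stably birationally bounded.
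\item
Only finitely many groups occur as the Brauer group of $X$.
\end{enumerate}
\end{corollary}

The corollary has content for $c\ge3$, where the quotients need not be rational. It does not follow from Birkar's boundedness theorem~\cite{Bi}. The GIT quotients of $X$ are of Fano type, but their log discrepancies can be arbitrarily small, see Remark~\ref{rem:git}, and varieties of Fano type are not birationally bounded~\cite{Lin,Ok}. Moreover, one cannot expect a biregular version: in Section~\ref{sec:dupl} we see that the number of moduli of $X$ is unbounded already for $c=3$ and Picard number three.

Theorem~\ref{thm:main1} is derived from our second result, which involves no group action. It says that on a smooth Fano variety, the singularities of an anticanonical divisor are controlled everywhere as soon as they are controlled along one subvariety. The loss depends only on the codimension of that subvariety.

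\begin{theorem}
\label{thm:main2}
Let $X$ be a smooth Fano variety and $D\sim_\QQ-K_X$ an effective $\QQ$-divisor. Assume that $(X,D)$ is log canonical in a neighbourhood of a closed subvariety $W\subseteq X$ of codimension $d$. Then
$$
\operatorname{lct}(X,D)\ \ge\ \frac{1}{1+4^d\,d!}.
$$
\end{theorem}

A lower bound depending on $\dim(X)$ follows from boundedness, and Birkar~\cite{Bi} proved such a bound also for singular Fano varieties. For $X=\PP_n$, a sharp bound in terms of the dimension of the non-klt locus is due to de Fernex, Ein and Musta\c t\u a~\cite{dFEM}. The new feature of Theorem~\ref{thm:main2} is that it is uniform over all smooth Fano varieties of all dimensions. Earlier bounds that are free of the dimension concern other invariants: Casagrande~\cite{Cas} bounds the drop of the Picard number on prime divisors, and Moraga~\cite{Mora} bounds complements in terms of the absolute complexity, which is defined via anticanonical boundaries rather than torus actions.

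The proof of Theorem~\ref{thm:main2} is in the spirit of Mori's bend and break~\cite{Mori}, with curves replaced by formal discs. These are wedges, in the sense of~\cite{LJ}, in the anticanonical cone. Given a divisorial valuation, we consider discs that join it to $W$, choose a nearly optimal one, and move the valuation along the disc until the degree drops. We use two ideas from the theory of arc spaces: Drinfeld's finite-dimensional models~\cite{Dr}, and the relation between Jacobians of families of arcs and log discrepancies~\cite{DL,ELM}.

Section~\ref{sec:discs} introduces the discs and provides the background on arcs. In Section~\ref{sec:constraints} we study discs of minimal degree, which is the core of the argument. The results stated above are proved in Section~\ref{sec:proofs}. Section~\ref{sec:dupl} contains the examples.

\tableofcontents

\section{Discs in the anticanonical cone}
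\label{sec:discs}

We set up the notation for this and the next section, and then recall some standard facts on solving equations in complete rings.

\begin{notation}
Let $X$ be a smooth Fano variety of dimension $n$ with anticanonical bundle $L$. Set
$$
R\ :=\ \bigoplus_{m\ge0}\Gamma(X,L^m),
\qquad
\ol X\ :=\ \Spec R,
\qquad
\wh X\ :=\ \ol X\setminus\{0\}.
$$
Homogeneous elements of $R$ are understood to be of positive degree; they generate the ideal $R_+$. The variety $\wh X$ is the canonical bundle of $X$ without its zero section. Given local coordinates $\eta_1,\ldots,\eta_n$ on $X$, write the points of $\wh X$ as $\eta_0\,d\eta_1\wedge\ldots\wedge d\eta_n$. Then
$$
\Omega\ :=\ d\eta_0\wedge d\eta_1\wedge\ldots\wedge d\eta_n
$$
is the differential of the tautological form. So it is a global nowhere vanishing form on $\wh X$, homogeneous of degree one.

Fix an irreducible closed subvariety $W\subseteq X$ of codimension $d\ge1$, with cone $\ol W\subseteq\ol X$ and ideal $I_W\subseteq R$. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over $X$, and $A(\mu):=\lambda A(E)$ for $\mu=\lambda\ord_E$ with $\lambda\in\QQ_{\ge0}$.
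\end{notation}

\begin{construction}
For every prime divisor $E$ over $X$ we fix a \emph{chart}. It consists of an affine open subset $X'$ of a smooth projective birational model $\wt X\to X$ containing $E$, a function $u\in\OO(X')$ and a homogeneous $f\in R$ such that
\begin{itemize}
\item $X'\cap E$ is non-empty and smooth, and its ideal is generated by $u$,
\item $X'\setminus E$ maps isomorphically onto $X_f$.
\end{itemize}
To obtain one, start with $X'$ and $u$ satisfying the first condition. Choose $f$ such that $\wt X\to X$ is an isomorphism over $X_f$ and the preimage of $X_f$ lies in $X'\setminus E$. Then remove from $X'$ the components of $V(f)$ other than $E$. The Jacobian determinant of $X'\to X$ is $u^{A(E)-1}$ up to a unit.
\end{construction}

\begin{definition}
Let $k\supseteq\KK$ be an algebraically closed field and $S:=k[[t,z]]$. A \emph{disc} is a $\KK$-morphism $\gamma\colon\Spec S\to\ol X$ that maps the punctured spectrum into $\wh X$. We write $\gamma(s)\in S$ for the pullback of $s\in R$. The completion of $S$ at the prime $\langle t\rangle$ is $k((z))[[t]]$, so $\gamma$ induces an arc
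$$
\Spec k((z))[[t]]\ \to\ \wh X\ \to\ X,
$$
its \emph{boundary arc}. We call $\gamma$ an \emph{$E$-disc} if
\begin{enumerate}
\item $\gamma(I_W)\subseteq zS$,
\item the boundary arc lifts to the chart $X'$ of $E$, and $u$ has finite order $r>0$ along the lift.
\end{enumerate}
We then set $\eps:=t^r$. The field $k$ and the number $r$ may vary with the disc.
\end{definition}

One may think of $\gamma$ as a map from the open unit disc over $k((t))$ to $X$ which sends the origin to $W$ and the boundary to the valuation $\ord_E$.

\begin{construction}
\label{constr:profile}
Let $\gamma$ be an $E$-disc. For $\tau\ge0$, let $v_\tau$ be the monomial valuation on $S$ with $v_\tau(\eps)=1$ and $v_\tau(z)=\tau$. The \emph{profile} of $\gamma$ is
$$
h(\tau)\ :=\ \min_s\frac{v_\tau(\gamma(s))}{\deg(s)},
$$
where $s$ runs through the homogeneous elements of $R$ or, equivalently, through finitely many generators. The function $h$ is concave, non-decreasing and piecewise linear with finitely many rational break points. Since the primes $\langle t\rangle$ and $\langle z\rangle$ map to $\wh X$, we have $h(0)=0$, and $h$ is eventually constant. The \emph{degree} and the \emph{height} of $\gamma$ are the initial slope and the final value of $h$:
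$$
\deg(\gamma)\ =\ \min_s\frac{\ord_z(\gamma(s)|_{t=0})}{\deg(s)},
\qquad
\hgt(\gamma)\ =\ \min_s\frac{v_0(\gamma(s)|_{z=0})}{\deg(s)}.
$$
The degree makes sense for any disc and is an integer. Indeed, $X$ is complete and $\wh X\to X$ is a $\KK^*$-torsor, so $z^{-e}\cdot\gamma|_{t=0}$ is an arc in $\wh X$ for a unique $e\in\ZZ$.

For $\tau\in\QQ_{\ge0}$ we define, after adjoining a root of $t$ if necessary, the \emph{subdisc} $\gamma_\tau$ by
$$
\gamma_\tau(s)\ :=\ \eps^{-h(\tau)\deg(s)}\,\gamma(s)(t,\eps^\tau z).
$$
The ideal generated by $\gamma_\tau(R_+)$ contains a power of $t$ and is not contained in $\langle t\rangle$. Hence $\gamma_\tau$ is a disc. It satisfies $\gamma_\tau(I_W)\subseteq zS$, and its degree is the right hand slope of $h$ at $\tau$.
\end{construction}

\begin{lemma}
\label{lem:exist}
If the center of $E$ on $X$ is disjoint from $W$, then $E$-discs exist, and all of them have positive degree.
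\end{lemma}

\begin{proof}
The model $\wt X$ is rationally connected~\cite{Cam,KMM}. So there is a morphism $\PP_1\to\wt X$ passing through a point of $X'\cap E$, a point over $W$ and a point of $X'\setminus E$; see~\cite[Thm.~IV.3.9]{Ko1}. Choose homogeneous coordinates $t,z$ such that the first two points are attained at $t=0$ and $z=0$. Pulling back sections gives a homomorphism $R\to\KK[t,z]$, which is an $E$-disc. An $E$-disc of degree zero would map all of $\Spec S$ to $\wh X$, and the image of the closed point in $X$ would lie in $W$ and in the center of $E$.
\end{proof}

Next comes Tougeron's implicit function theorem~\cite{To}, in the form we need.

\begin{lemma}
\label{lem:newton}
Let $C$ be a ring, complete with respect to an ideal $I$. Let $G=(G_1,\ldots,G_l)$ be polynomials over $C$ in $y=(y_1,\ldots,y_l)$. Denote by $\delta$ the determinant and by $J^*$ the adjugate of their Jacobian matrix. Let $y^0\in C^l$ and $b\in I$ be such that $\delta_0:=\delta(y^0)$ is a non-zerodivisor and
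$$
J^*(y^0)\,G(y^0)\ \equiv\ 0 \mod b\delta_0^2.
$$
Then $G$ has a unique zero $y\equiv y^0 \bmod \delta_0I$, and this zero satisfies $y\equiv y^0 \bmod b\delta_0$.
\end{lemma}

\begin{proof}
We have $J^*(y^0)G(y^0+\delta_0w)=\delta_0^2(bw^0+w+Q(w))$, where $w^0\in C^l$ and $Q$ has only terms of degree at least two. The map $w\mapsto-bw^0-Q(w)$ is a contraction on $I^{\oplus l}$. Substituting $w=bw'$ shows that its fixed point is a multiple of $b$.
\end{proof}

\begin{remark}
\label{rem:pres}
Let $Y$ be an affine scheme of finite type over a noetherian ring $B$. Let $x=(x_0,\ldots,x_n)$ be functions on $Y$ which are \'etale coordinates over $B$ at a point $P$, and let $g\in\OO(Y)$ with $g(P)\ne0$. Then there are generators $(x,y_1,\ldots,y_l)$ of $\OO(Y)$ and relations $G_1,\ldots,G_l$ such that $\delta:=\det(\partial G/\partial y)$ has the following properties: it does not vanish at $P$, it is a multiple of $g$ in $\OO(Y)$, and the schemes $Y$ and $V(G)$ coincide where $\delta\ne0$.

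Indeed, take relations generating the ideal of $Y$ near $P$, and a polynomial $g'$ with $g'(P)\ne0$ that multiplies this ideal into $\langle G\rangle$. Then add a variable $y'$ vanishing on $Y$ and the relation $gg'y'$. Note that every zero of $G$ at which $\delta$ is a non-zerodivisor is a point of $Y$.
\end{remark}

The last two lemmas are variants of well known facts on arcs; compare~\cite{DL,ELM}. In both, $k'$ is any field containing $\KK$.

\begin{lemma}
\label{lem:lift}
Let $\alpha,\beta\colon\Spec k'[[t]]\to X$ be arcs. Assume that $\alpha$ lifts to the chart of $E$ with $u$ of order $r>0$, and that $\beta\equiv\alpha \bmod t^{2A(E)r}$. Then $\beta$ also lifts to the chart with $u$ of order $r$.
\end{lemma}

\begin{proof}
Write $X'\to X$ in formal coordinates over $k'$. Its Jacobian has order $(A(E)-1)r$ along the lift of $\alpha$. The proof of Lemma~\ref{lem:newton} applies to power series as well. With $b=t^{2r}$, it gives a lift of $\beta$ congruent to that of $\alpha$ modulo $t^{(A(E)+1)r}$.
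\end{proof}

\begin{lemma}
\label{lem:val}
Let $\alpha\colon\Spec k'[[t]]\to X$ be an arc, and let $\partial_1,\ldots,\partial_n$ be $\KK$-derivations of $k'[[t]]$ that do not decrease $\ord_t$. Assume that $\det(\partial_i\alpha(\eta_j))$ has finite order $N$, where the $\eta_j$ are local coordinates on $X$. Then $\alpha$ is dominant, and the valuation $\mu$ induced by $\ord_t$ on $\KK(X)$ is trivial or divisorial, with $A(\mu)\le N$.
\end{lemma}

\begin{proof}
The $\alpha(\eta_j)$ are algebraically independent, so $\alpha$ is dominant. Let $\xi$ be the image of the closed point. If $\xi$ has codimension at least two, shrink the variety so that the closure of $\xi$ is smooth, and blow it up. The arc lifts, and by the chain rule the order of the determinant drops by the order of the relative canonical divisor, which is positive. After finitely many steps, $\xi$ has codimension at most one. In codimension zero, $\mu$ is trivial. Otherwise $\mu=\lambda\ord_E$, where $E$ is the closure of $\xi$, and the order of the determinant has become $N-\lambda(A(E)-1)$. Taking an equation of $E$ as one of the coordinates shows that this order is at least $\lambda$.
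\end{proof}

\section{Constraints on discs of minimal degree}
\label{sec:constraints}

We denote by $e(E)$ the minimal degree of an $E$-disc. The goal of this section is the following statement. It lowers $e(E)$ at a cost that does not involve $n$.

\begin{proposition}
\label{prop:step}
Let $E$ be a prime divisor over $X$ whose center is disjoint from~$W$, and set $e:=e(E)$. Then there are a rational number $0<\tau<4A(E)$ and a valuation $\mu$ on $\KK(X)$ such that
\begin{enumerate}
\item $\mu$ is trivial, or a rational multiple of some $\ord_{E'}$ with $e(E')<e$,
\item $A(\mu)\le A(E)+(d-e)\tau$,
\item $\mu(D)\ge\ord_E(D)-e\tau$ for every effective $D\sim_\QQ-K_X$.
\end{enumerate}
\end{proposition}

We obtain it at the end of the section by combining Propositions~\ref{prop:cut} and~\ref{prop:generic}. From now on, $E$ is fixed and $a:=A(E)$. First we show that a disc can be shortened if its profile stays linear for too long.

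\begin{proposition}
\label{prop:cut}
Let $\gamma$ be an $E$-disc of degree $e\ge1$ with $h(4a)=4ae$. Then there is an $E$-disc $\gamma'$ of degree $e$ with $\hgt(\gamma')=\hgt(\gamma)-2ae$.
\end{proposition}

\begin{proof}
The subdisc $g:=\gamma_{2a}$ has the desired values at $z=0$, and we will repair its boundary arc. We extend scalars from $\KK$ to $k$. Consider the local domain
$$
\Lambda\ :=\ k[[t,z,z']]\,/\,\langle zz'-\eps^{4a}\rangle .
$$
If $s$ is homogeneous of degree $m$ and $j<me$, then, by assumption, the coefficient of $z^j$ in $\gamma(s)$ is divisible by $\eps^{4a(me-j)}$. Hence $z^{-e}\cdot\gamma$ is a morphism $\Spec\Lambda\to\ol X$. By the definition of $e$, it sends the closed point to a point $\wh p\in\wh X(k)$. Let $p\in X(k)$ be the image of $\wh p$. The boundary arcs of $\gamma$ and $g$ arise from $\Spec\Lambda\to X$ by the substitutions
\begin{equation}
\label{eq:subst}
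(z,z')\ \mapsto\ (z,\ \eps^{4a}/z),
\qquad\qquad
(z,z')\ \mapsto\ (\eps^{2a}z,\ \eps^{2a}/z)
\end{equation}
respectively, and we have $g|_{t=0}=z^e\cdot\wh p$.

Choose homogeneous $s_0,\ldots,s_n$ of a common degree such that $s_0(p)\ne0$ and the $\eta_i:=s_i/s_0$ are local parameters at $p$. Write the pullback of $\eta_i$ to $\Lambda$ as
$$
b_i+c_i(z)+c_i'(z'),
\qquad
b_i\in k[[t]],\quad c_i\in zk[[t,z]],\quad c_i'\in z'k[[t,z']].
$$
The functions $x=(s_0,\ldots,s_n)$ are \'etale coordinates on $\ol X$ at $\wh p$. Take $y,G,\delta$ as in Remark~\ref{rem:pres}, with $\delta$ a multiple of $s_0$, and set $\delta_0:=g(\delta)$. Then $\delta_0|_{t=0}=\delta(z^e\cdot\wh p)$ is a non-zero polynomial in $z$. Fix an integer $N$ exceeding $e$ times the degrees of a set of generators of $R$, and put
$$
\psi\ :=\ z^N\delta_0^2,
\qquad
x_0'\ :=\ g(s_0),
\qquad
x_i'\ :=\ g(s_i)+g(s_0)\,c_i(\psi)\quad(1\le i\le n).
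$$
We have $x'\equiv g(x) \bmod \psi$. So $G(x',g(y))$ is divisible by $\psi$, and $\delta(x',g(y))$ equals $\delta_0$ up to a unit. Lemma~\ref{lem:newton} with $b=z^N$ yields $\gamma'\colon\Spec S\to\ol X$ with
$$
\gamma'(x)\ =\ x',
\qquad\qquad
\gamma'\ \equiv\ g \mod z^N\delta_0.
$$
Since $\delta_0$ lies in the ideal generated by $g(R_+)$, Nakayama's lemma shows that $\gamma'(R_+)$ generates the same ideal. Thus $\gamma'$ is a disc, and it agrees with $g$ at $z=0$. By the choice of $N$, the arc $z^{-e}\cdot\gamma'|_{t=0}$ is regular and passes through $\wh p$. In particular, $\deg(\gamma')=e$.

It remains to see that the boundary arc $\beta$ of $\gamma'$ lifts to $X'$ with the same order $r$ of $u$ as for $\gamma$. As $\psi|_{t=0}$ is a non-zero non-unit, the substitution $z\mapsto\psi$ extends from $S$ to an endomorphism of $k((z))[[t]]$ fixing $t$. Applying it to the boundary arc of $\gamma$ gives an arc $\alpha$ which lifts to $X'$ with $u$ of order $r$. From~\eqref{eq:subst} we infer
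$$
\alpha(\eta_i)\ \equiv\ b_i+c_i(\psi)\ \equiv\ \beta(\eta_i) \mod \eps^{2a}.
$$
Modulo $t$, both $\alpha$ and $\beta$ come from arcs $\Spec k[[z]]\to X$ through $p$. As $\eta$ is \'etale at $p$, they agree modulo $t$, and then also modulo $\eps^{2a}$. Now Lemma~\ref{lem:lift} applies.
\end{proof}

Our second task is to replace a disc by one that moves in all directions allowed by the constraints. We begin by encoding the boundary condition in a modification of $\ol X\times\KK$.

\begin{construction}
Regard $\eps$ as a variable and set $B:=\KK[\eps]$. With $\wh X':=X'\times_X\wh X$, define
$$
U\ :=\ \Spec\,\OO(\wh X')[\eps,w^{\pm1}]\,/\,\langle u-\eps w\rangle .
$$
Then $U$ is smooth over $B$, and $\OO(U)$ is a subring of $\OO(U)[\eps^{-1}]=R_f[\eps^{\pm1}]$. On $\wh X'$, the function $f$ is a power $u^j$ times a unit. Hence $f_1:=f/\eps^j$ is a unit on $U$. Multiply finitely many generators of $\OO(U)$ by a power of $f_1$ so that they lie in $R[\eps^{\pm1}]$. These products, together with $f_1$ and $R[\eps]$, generate an algebra
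$$
\mathcal A\ \subseteq\ \OO(U)\cap R[\eps^{\pm1}].
$$
For $Y:=\Spec\mathcal A$ we have $Y_{f_1}=U$ and $Y_\eps=\ol X\times\KK^*$. The open subset $Y^\circ:=U\cup(\wh X\times\KK^*)$ of $Y$ is smooth over $B$.
\end{construction}

\begin{lemma}
\label{lem:Y}
The form $\eps^{-a}\Omega$ generates the relative canonical sheaf of $Y^\circ$ over $B$. The $E$-discs correspond to the morphisms $\Spec S\to Y$ that send $\eps$ to a positive power of $t$, the ideal $I_W$ into $zS$, and the punctured spectrum into $Y^\circ$.
\end{lemma}

\begin{proof}
On $\wh X'$, the form $\Omega$ is $u^{a-1}$ times a generator. Relative to $B$ we have $du=\eps\,dw$, which gives the first assertion. An $E$-disc defines compatible homomorphisms $R[\eps^{\pm1}]\to S[t^{-1}]$ and $\OO(U)\to k((z))[[t]]$. So it maps $\mathcal A$ into the intersection of these two rings, which is $S$. The prime $\langle t\rangle$ goes to $U$, and the primes not containing $t$ go to $\wh X\times\KK^*$. Conversely, a morphism as in the statement sends $\langle t\rangle$ to $U$, which gives the lift of the boundary arc.
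\end{proof}

The following is Drinfeld's model~\cite{Dr}, taken relative to $B$ and used globally rather than in a formal neighbourhood.

\begin{construction}
\label{constr:model}
Fix $x,y,G,\delta$ for $Y$ as in Remark~\ref{rem:pres}, and an integer $\ell\ge0$. For a $B$-algebra $C$ and a monic $q_1\in C[z]$ of degree $\ell$, set $q:=zq_1$ and let $C_q$ be the $q$-adic completion of $C[z]$. Then $q$ is a non-zerodivisor in $C_q$, and there is a Taylor expansion map $C_q\to C[[z]]$. A \emph{pair over $C$} is a pair $(q_1,\gamma)$, where $\gamma\colon\mathcal A\to C_q$ is a $B$-homomorphism with $\gamma(\delta)\in q_1C_q^*$.

Consider triples $(q_1,x^0,y^0)$, where $x^0$ and $y^0$ are tuples of polynomials of degrees less than $3(\ell+1)$ and $2(\ell+1)$ respectively, subject to
\begin{equation}
\label{eq:model}
\delta(x^0,y^0)\ \in\ q_1C_q^*,
\qquad\qquad
(J^*G)(x^0,y^0)\ \equiv\ 0\mod q_1q^2.
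\end{equation}
These conditions say that certain remainders vanish and that a resultant is invertible. So the triples are the $C$-points of an affine $B$-scheme $M$ of finite type.

Every pair has an associated triple $(q_1,\ \gamma(x)\bmod q^3,\ \gamma(y)\bmod q^2)$; here~\eqref{eq:model} follows by Taylor expansion of $G$ and $\delta$. Conversely, by Lemma~\ref{lem:newton} with $b=zq$, every triple comes from a unique pair with $\gamma(x)=x^0$. Thus $M$ carries a universal pair, and every pair is congruent modulo $q^2$ to the pullback of the universal pair along its triple.

Evaluation at $z=0$ gives a morphism $M\to Y$. Let $M_W\subseteq M$ be the scheme-theoretic preimage of $\ol W$. Let $M^\circ\subseteq M$ be the open set over which the universal pair maps the finite $M$-scheme $V(q)$ into $Y^\circ$.
\end{construction}

\begin{remark}
\label{rem:adjust}
Let $C'\to C$ be a surjection with kernel $I$ of square zero, and let $(q_1,\gamma)$ be a pair over $C$. The ring $C'_{q'}$ does not depend on the monic lift $q_1'$ of $q_1$. For any lift $\gamma'\colon\mathcal A\to C'_{q'}$ of $\gamma$, one can choose $q_1'$ such that $(q_1',\gamma')$ is a pair. Indeed, up to a unit we have $\gamma'(\delta)=q_1'+\rho$, where $\rho$ has coefficients in $I$. Dividing $\rho=q_1'\rho_1+\rho_0$ with $\deg(\rho_0)<\ell$ gives $q_1'+\rho=(q_1'+\rho_0)(1+\rho_1)$.
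\end{remark}

\begin{lemma}
\label{lem:smooth}
The evaluation $M^\circ\to Y^\circ$ is smooth. In particular, the scheme $M_W^\circ:=M_W\cap M^\circ\cap\{\eps\ne0\}$ is reduced.
\end{lemma}

\begin{proof}
We check the infinitesimal criterion. Take $C'\to C$ as above, a $C$-point of $M^\circ$ with pair $(q_1,\gamma)$, and a lift of $\gamma|_{z=0}$ to $C'$. Since $q$ lies in the Jacobson radical of $C_q$, these data give a point of $Y^\circ$ with values in $C_q\times_CC'$. The map $C'_{q'}\to C_q\times_CC'$ is surjective with kernel of square zero, and $Y^\circ$ is smooth over $B$. So the point lifts to $C'_{q'}$. Remark~\ref{rem:adjust} turns the lift into a pair, and its triple is the required $C'$-point. Finally, $M_W^\circ$ is smooth over the variety $(\ol W\setminus\{0\})\times\KK^*$.
\end{proof}

By a \emph{coefficient derivation} we mean a $k[[t]]$-linear combination $\partial$ of $\KK$-derivations of $k$, acting on the coefficients of series in $t$ and $z$. For a disc $\gamma$, the composition $\partial\gamma$ is a vector field along $\gamma$.

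\begin{proposition}
\label{prop:generic}
For every $E$-disc $\gamma$ there are an $E$-disc $\wt\gamma$ and coefficient derivations $\partial_0,\ldots,\partial_n$ such that
$$
\deg(\wt\gamma)\le\deg(\gamma),
\qquad
\hgt(\wt\gamma)\le\hgt(\gamma),
\qquad
\Omega(\partial_0\wt\gamma,\ldots,\partial_n\wt\gamma)\ \in\ \eps^az^dS^*.
$$
\end{proposition}

\begin{proof}
\emph{Step 1: we place $\gamma$ in a model.}
Set $e:=\deg(\gamma)$. Choose homogeneous $s,s'\in R$ attaining the minima that define the degree and the height of $\gamma$. Apply Remark~\ref{rem:pres} to $Y$ at the image of $\langle t\rangle$, with $\delta$ a multiple of $f_1s$. By Weierstrass preparation, $\gamma(\delta)$ is a unit times a distinguished polynomial $q_1$, whose degree $\ell$ is at least $e\deg(s)$. We have $k[[t]]_q=S$. So $(q_1,\gamma)$ is a pair over $k[[t]]$, and its triple is a morphism $\xi\colon\Spec k[[t]]\to M_W$ sending the generic point to $M_W^\circ$.

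Consider the Taylor expansions of $s$ and $s'$ along the universal pair. Let $\sigma\in\OO(M)$ be the coefficient of $z^{e\deg(s)}$ in the first, and $\sigma'\in\OO(M)$ the constant coefficient of the second. The pullback of the universal pair along $\xi$ agrees with $\gamma$ modulo $q^2$, and $q^2\equiv z^{2\ell+2}\bmod t$. Hence $\xi(\sigma)$ is a unit, and $v_0(\xi(\sigma'))=\hgt(\gamma)\deg(s')$.

\emph{Step 2: we define $\wt\gamma$.}
Let $M_1$ be an irreducible component of $M_W$ containing the image of $\xi$, with its reduced structure and function field $K$. It meets $M_W^\circ$. So, by Lemma~\ref{lem:smooth}, the local ring of $M_W$ at the generic point of $M_1$ is $K$. On the normalization of $M_1\cap\{\sigma\ne0\}$ there is a prime component $Z$ of $\dv(\eps)$ with
\begin{equation}
\label{eq:max}
\frac{\ord_Z(\sigma')}{\ord_Z(\eps)}\ \le\ v_0(\xi(\sigma')).
\end{equation}
Otherwise, $(\sigma')^j/\eps^i$ would be integral over $\OO(M_1)[\sigma^{-1}]$ for some $i/j>v_0(\xi(\sigma'))$, and pulling back an integral equation along $\xi$ would give a contradiction.

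Choose $t_1,\ldots,t_p\in\OO(M_W)$ restricting to a transcendence basis of $\KK(Z)$ over $\KK$. Then $K$ is algebraic over $\KK(\eps,t_1,\ldots,t_p)$. The completed local ring of $Z$ has a coefficient field containing the $t_j$. From now on, $k$ denotes the algebraic closure of this field. We obtain an embedding of the local ring of $Z$ into $k[[t]]$ with $t_j\in k$ and $\eps=t^r$, where $r=\ord_Z(\eps)$.

This is a $k[[t]]$-point $\iota$ of $M_W$. Let $(q_1,\gamma^\sharp)$ be its pair. By Hensel's lemma, $k[[t]]_q$ is a product $S\times S'$, where the projection to $S$ is the Taylor expansion. Let $\wt\gamma\colon\mathcal A\to S$ be the first component of $\gamma^\sharp$. A prime of $S$ not containing $q_1$ maps to $Y_\delta\subseteq U$. A non-maximal prime containing $q_1$ is a point of $V(q)$ over $k((t))$, and it maps to $Y^\circ$ because the generic point of $M_1$ lies in $M^\circ$. Thus $\wt\gamma$ is an $E$-disc by Lemma~\ref{lem:Y}. As $\iota(\sigma)$ is a unit, we have $\deg(\wt\gamma)\le e$, and~\eqref{eq:max} gives $\hgt(\wt\gamma)\le\hgt(\gamma)$.

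\emph{Step 3: we describe the vector fields along $\wt\gamma$.}
Consider the $S$-modules
$$
\Theta\ :=\ \operatorname{Der}_B(\mathcal A,S),
\qquad
\Theta_W\ :=\ \{\theta\in\Theta;\ \theta(I_W)\subseteq zS\}.
$$
Being the dual of a finitely generated module over a regular local ring of dimension two, $\Theta$ is free. On the punctured spectrum, it is the pullback of the relative tangent bundle of $Y^\circ$. By Lemma~\ref{lem:Y}, the form $\Omega$ takes a value in $\eps^aS^*$ on every basis of $\Theta$.

The quotient $\Theta/\Theta_W$ is a finitely generated torsion free $k[[t]]$-module. Its rank is the codimension of the Zariski tangent space of $\ol W$ in that of $\wh X$ at the $k((t))$-point $\wt\gamma|_{z=0}$, hence at most $d$. So $\Theta$ has a basis $\theta_0,\ldots,\theta_n$ with
\begin{equation}
\label{eq:basis}
z\theta_0,\ \ldots,\ z\theta_{d-1},\ \theta_d,\ \ldots,\ \theta_n\ \in\ \Theta_W.
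\end{equation}

\emph{Step 4: for every $\theta\in\Theta_W$ there is a coefficient derivation $\partial$ with $\partial\wt\gamma-\theta\in z^2\Theta$.}
Extend $\theta$ by zero on $S'$, and let $\varrho$ be a variable with $\varrho^2=0$. By Remark~\ref{rem:adjust}, the homomorphism $\gamma^\sharp+\varrho\theta$ is part of a pair over $k[[t]][\varrho]$. Its triple is a point of $M_W$ lifting $\iota$, hence of the form $\iota+\varrho\Delta$ with a $B$-derivation $\Delta\colon\OO(M_W)\to k[[t]]$. Pull back the universal pair along $\iota+\varrho\Delta$ and expand at $z=0$. The result is $\wt\gamma+\varrho\theta'$, where $\theta'$ is obtained by applying $\Delta$ to the universal Taylor coefficients. By Construction~\ref{constr:model}, the values of $\theta'-\theta$ are divisible by $q^2$. Thus $\theta'-\theta\in z^2\Theta$.

Since $K$ is a localization of $\OO(M_W)$, the derivation $\Delta$ extends to $K\to k((t))$. The coefficient derivation
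$$
\partial\ :=\ \sum_{j=1}^p\Delta(t_j)\,\frac{\partial}{\partial t_j}
$$
agrees with $\Delta$ on $\KK(\eps,t_1,\ldots,t_p)$, and hence on the algebraic extension $K$. Therefore $\theta'=\partial\wt\gamma$.

Finally, apply Step~4 to the $n+1$ elements in~\eqref{eq:basis}. In the basis $\theta_0,\ldots,\theta_n$, the resulting $\partial_i\wt\gamma$ have a matrix congruent to $\operatorname{diag}(z,\ldots,z,1,\ldots,1)$ modulo $z^2$. Its determinant lies in $z^dS^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By Lemma~\ref{lem:exist}, the number $e$ is defined and positive. Let $h_0\ge0$ be the infimum of the heights of the $E$-discs of degree $e$. By Proposition~\ref{prop:generic} and minimality of $e$, there is an $E$-disc $\gamma$ of degree $e$ with $\hgt(\gamma)<h_0+1$ and
$$
\Omega(\partial_0\gamma,\ldots,\partial_n\gamma)\ \in\ \eps^az^dS^*
$$
for suitable coefficient derivations. Let $\tau$ be the first break point of its profile, so that $h(\tau)=e\tau$. Then $\tau<4a$, because otherwise Proposition~\ref{prop:cut} would produce an $E$-disc of degree $e$ and height less than $h_0$.

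The subdisc $\gamma_\tau$ has degree less than $e$. Coefficient derivations commute with the passage to $\gamma_\tau$, and $\Omega$ has degree one. Hence
$$
\Omega(\partial_0\gamma_\tau,\ldots,\partial_n\gamma_\tau)\ \in\ \eps^{a+d\tau-e\tau}z^dS^*.
$$
Over $k((z))[[t]]$, the left hand side is the determinant of the $\partial_i\gamma_\tau(\eta_j)$, where $0\le i,j\le n$. Expanding along $\eta_0$, we find $n$ of the derivations whose determinant on $\eta_1,\ldots,\eta_n$ has $v_0$-value at most $a+(d-e)\tau$. Let $\mu$ be the valuation induced by $v_0$ via the boundary arc of $\gamma_\tau$. By Lemma~\ref{lem:val}, it is trivial or divisorial and satisfies~(2).

If $\mu$ is a positive multiple of $\ord_{E'}$, then the boundary arc lifts to the chart of $E'$, its closed point going to the generic point of $E'$. So $\gamma_\tau$ is an $E'$-disc, which gives~(1). For~(3), write $D=\frac1m\dv(s)$ with $s\in R$ of degree $m$. Then
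$$
\mu(D)\ =\ \tfrac1m\,v_\tau(\gamma(s))-e\tau
\ \ge\ \tfrac1m\,v_0(\gamma(s))-e\tau
\ \ge\ \ord_E(D)-e\tau.
$$
\end{proof}

\section{Proof of Theorems~\ref{thm:main1} and~\ref{thm:main2}}
\label{sec:proofs}

Theorem~\ref{thm:main2} follows by iterating Proposition~\ref{prop:step}. The number of steps is not bounded. However, every step of degree above $d$ is paid for by a drop of the log discrepancy, and there are at most $d$ other steps.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We may assume that $W$ is irreducible and $d\ge1$. Let $E$ be a prime divisor over $X$ and $\mu_0:=\ord_E$. Apply Proposition~\ref{prop:step} repeatedly, rescaling at each step, until the valuation is trivial or its center meets $W$. We obtain valuations $\mu_0,\ldots,\mu_N$ with log discrepancies $A_i:=A(\mu_i)$, integers $e_0>\ldots>e_{N-1}\ge1$ and numbers $0<\tau_i<4A_i$ such that
$$
A_{i+1}\ \le\ A_i+(d-e_i)\tau_i,
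\qquad\qquad
\mu_{i+1}(D)\ \ge\ \mu_i(D)-e_i\tau_i.
$$
Since $(X,D)$ is log canonical near $W$, we have $\mu_N(D)\le A_N$. Summing up gives
$$
\ord_E(D)\ \le\ A_0+d\,(\tau_0+\ldots+\tau_{N-1}).
$$
Let $j$ be the number of indices $i$ with $e_i>d$. Then $\tau_0+\ldots+\tau_{j-1}\le A_0-A_j$. For $i\ge j$ we have $A_{i+1}\le(1+4(d-e_i))A_i$. As the $e_i$ decrease strictly, this implies
$$
A_i\ \le\ P_{d-e_i}A_j,
\qquad\text{where}\quad
P_m\ :=\ \prod_{0\le l<m}(1+4l).
$$
From $P_0=1$ and $P_m\le4^{m-1}m!$ for $m\ge1$, induction gives $P_0+\ldots+P_{d-1}\le4^{d-1}(d-1)!$. Hence
$$
\tau_0+\ldots+\tau_{N-1}\ \le\ A_0-A_j+4^d(d-1)!\,A_j\ \le\ 4^d(d-1)!\,A_0.
$$
Altogether, $\ord_E(D)\le(1+4^dd!)A(E)$.
\end{proof}

Now let a torus $\TT$ act effectively on $X$ with complexity $c$. The action lifts to $L$. We need the following standard facts on extremal components.

\begin{remark}
\label{rem:BB}
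Let $F\subseteq X^\TT$ be extremal. Twist the linearization of $L$ such that $\TT$ acts trivially on $L|_F$, and let $R_F\subseteq R$ be the ring of invariants for this action. By Serre vanishing and reductivity, the restriction map
\begin{equation}
\label{eq:res}
R_F\ \to\ \bigoplus_{m\ge0}\Gamma(F,L^m)
\end{equation}
is surjective in large degrees. It is injective, because an invariant rational function defined at the general point of $F$ is determined by its restriction to $F$.

Let $s\in R_F$ be non-zero and homogeneous, and let $\lambda$ be any one-parameter subgroup with $X^\lambda=X^\TT$ and source $F$. The general point of the affine variety $X_s$ has its $\lambda$-limit in $X_s$. So $\OO(X_s)$ is non-negatively graded by $\lambda$, and \emph{every} point of $X_s$ has its limit in $F\cap X_s$. The limit maps glue to a $\TT$-invariant retraction $\pi_F$ from an open neighbourhood of $F$ onto $F$. For $s'\in R_F$ of the same degree as $s$, the function $s'/s$ is the pullback under $\pi_F$ of its restriction to $F$. By Bia\l ynicki-Birula~\cite[Thm.~2.5]{BB}, there is a dense open $F_0\subseteq F$ such that $\pi_F^{-1}(F_0)$ is equivariantly the product of $F_0$ with a $\TT$-module. In particular, $\dim(F)\le c$.
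\end{remark}

\begin{lemma}
\label{lem:vanish}
If $F$ is extremal, then~\eqref{eq:res} is an isomorphism, and $H^i(F,L^m)=0$ holds for all $i>0$ and $m\ge0$.
\end{lemma}

\begin{proof}
The map~\eqref{eq:res} is a finite birational extension of the normal ring $R_F$, hence an isomorphism. The section ring of an ample line bundle on a smooth projective variety has rational singularities if and only if all non-negative powers of the bundle have no higher cohomology~\cite[Prop.~3.13]{Ko2}. So $R$ has rational singularities by Kodaira vanishing. By Boutot's theorem~\cite{Bo}, the same holds for the ring of invariants $R_F$, and the criterion gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We may assume $c\ge1$. Set $\kappa:=c(1+4^cc!)$. Fix a point $x'\in X$ at which all the $\pi_F$ are defined and whose orbit has codimension $c$. We claim that there is an extremal component $F$ such that, for all $m\ge1$, every non-zero section of $L^m|_F$ has multiplicity at most $m\kappa$ at $\pi_F(x')$.

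Assume the contrary. By Lemma~\ref{lem:vanish}, after passing to powers, we find for each extremal $F$ a non-zero $s_F\in R_F$, all of one degree $m$, such that $s_F|_F$ has multiplicity greater than $m\kappa$ at $\pi_F(x')$. By Remark~\ref{rem:BB}, each $s_F$ has multiplicity greater than $m\kappa$ along the orbit $\TT\cdot x'$.

Choose $x\in X$ with an orbit of codimension $c$ such that no $s_F$ vanishes at $x$, and let $W$ be the closure of $\TT\cdot x$. Every fixed point of $W$ is the limit of $x$ under some $\lambda$ with $X^\lambda=X^\TT$. By Remark~\ref{rem:BB}, it lies in $X_{s_F}$, where $F$ is the source of $\lambda$. So the set of common zeros of the $s_F$ in $W$ is closed, invariant and without fixed points, hence empty.

Let $s$ be a general linear combination of the $s_F$ and $D:=\frac1m\dv(s)$. By Bertini's theorem, $(X,D)$ is log canonical near $W$. The divisor $E$ obtained by blowing up $\TT\cdot x'$ has $A(E)=c$ and $\ord_E(D)>\kappa$. This contradicts Theorem~\ref{thm:main2} and proves the claim.

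For $F$ as in the claim, Lemma~\ref{lem:vanish} and a count of Taylor coefficients give
$$
0\ \le\ \chi(F,L^m)\ =\ \dim\Gamma(F,L^m)\ \le\ \binom{m\kappa+c}{c}
\qquad\text{for } m=0,\ldots,c.
$$
So there are only finitely many possibilities for the Hilbert polynomial of $(F,L|_F)$. By Matsusaka's theorem~\cite{Ma}, the polarized smooth projective varieties with a given Hilbert polynomial form a bounded family.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:birat}]
A faithful $\TT$-module is equivariantly birational to the product of $\TT$ with a projective space carrying the trivial action. So~(1) follows from Theorem~\ref{thm:main1} and Remark~\ref{rem:BB}. The Brauer group is a stable birational invariant of smooth projective varieties, hence $X$ and $F$ have the same one. As $F$ is rationally connected, this group is the sum of the torsion subgroups of the $H^3(F,\ZZ_l)$. These are locally constant in smooth projective families, which gives~(2).
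\end{proof}

\section{Duplicating free weights and unbounded moduli}
\label{sec:dupl}

We show that two natural strengthenings of Corollary~\ref{cor:birat} fail. The first concerns the GIT quotient for the canonical linearization of $L$.

\begin{remark}
\label{rem:git}
Let $v_0,\ldots,v_c\in\ZZ^c$ be the primitive ray generators of a well formed weighted projective space $\PP(a_0,\ldots,a_c)$, and set $n:=a_0+\ldots+a_c-1$. Sending $a_i$ of the ray generators of $\PP_n$ to $v_i$ defines a surjection $\ZZ^n\to\ZZ^c$. Its kernel gives a torus acting with complexity $c$ on $\PP_n$. The invariant sections of $L^m$ are spanned by the linear forms $w$ on $\ZZ^c$ with $w(v_i)\ge-m$ for all $i$. Thus the quotient is $\PP(a_0,\ldots,a_c)$. For $c\ge2$, these varieties are unbounded and have arbitrarily small log discrepancies.
\end{remark}

Secondly, the complexity does not bound the number of moduli. We use a family of deformations of the threefold No.~4.C of~\cite[Thm.~1.2]{FHN}, and make its total space Fano by the duplication of a free weight introduced in~\cite[Sec.~5]{FHN}.

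\begin{construction}
Let $m\ge2$ and let $f\in\KK[S_0,S_1]$ be a squarefree form of degree $b\ge3$. Grade $\KK[T_1,\ldots,T_6,S_0,\ldots,S_m]$ by the columns of
$$
\left[
\begin{array}{cccccc|ccc}
0&0&2b&-b&0&0&1&\ldots&1\\
1&0&1&0&1&0&0&\ldots&0\\
0&1&0&1&0&1&0&\ldots&0
\end{array}
\right].
$$
This is the Cox ring of a toric $\PP_2\times\PP_2$-bundle $Z$ over $\PP_m$ with fiber coordinates $[T_1,T_3,T_5]$ and $[T_2,T_4,T_6]$. Set
$$
X(f,m)\ :=\ V\bigl(T_1T_2^2+T_3T_4^2+T_5T_6^2+f(S_0,S_1)\,T_1T_4T_6\bigr)\ \subseteq\ Z.
$$
Passing from $m$ to $m+1$ duplicates the free weight $\deg(S_m)$.
\end{construction}

\begin{proposition}
For $m\ge3b$, the variety $X(f,m)$ is a smooth Fano variety of dimension $m+3$ and Picard number three with a torus action of complexity three. Its isomorphism class determines $f$ up to finitely many $\mathrm{GL}_2$-orbits. In particular, these varieties depend on $b-3$ moduli.
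\end{proposition}

\begin{proof}
Write $X:=X(f,m)$. The equation is linear in $T_1,T_3,T_5$, and its coefficients vanish simultaneously only for $T_2=T_4=T_6=0$. So $X$ is a $\PP_1$-bundle over a $\PP_2$-bundle over $\PP_m$. This gives smoothness, the dimension and the Picard number. The nef cone of $Z$ is generated by $(1,0,0)$, $(2b,1,0)$ and $(0,0,1)$. By adjunction, $-K_X$ is the restriction of
$$
(m+1+b,\,2,\,1)\ =\ (m+1-3b)(1,0,0)+2(2b,1,0)+(0,0,1),
$$
which is ample. Inside the $(m+4)$-dimensional torus of $Z$, require that $S_0/S_1$ is invariant and that the four summands of the equation have the same weight. These are four independent conditions, so an $m$-dimensional torus acts effectively on $X$.

Each fiber of $X\to\PP_m$ has two elementary contractions. One is a $\PP_1$-bundle, and the other is a conic bundle with discriminant $T_1(4T_3T_5-f^2T_1^2)$. This curve is a triangle over the points of $V(f)\subseteq\PP_m$, and the union of a line and a smooth conic over all other points. Hence the morphism $X\to\PP_m$ determines the arrangement $V(f)$ of $b$ hyperplanes in a pencil, and thus the $\mathrm{GL}_2$-orbit of $f$. It remains to note that a Fano variety has only finitely many contractions.
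\end{proof}

\begin{remark}
We do not know the optimal constant in Theorem~\ref{thm:main2}. It must depend on $d$: for $D=(d+1)H$ with a hyperplane $H\subseteq\PP_d$ and a point $W$ outside $H$, the log canonical threshold is $1/(d+1)$.
\end{remark}

\end{document}
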